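\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cf}{C^{\mathsf{fix}}}
\newcommand{\Ca}{C^{\mathsf{ad}}}
\newcommand{\mypar}[1]{\bigskip\noindent{\bf #1.}}

\title{The Interactive Capacity of Deterministic Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two-party conversations over a binary channel on which an adversary may flip an $\eps$ fraction of the bits. An interactive code must reproduce the transcript of any protocol in which the parties take turns. Deterministic codes are known to reach rate $1-O(\sqrt{H(\eps)})$, where $H(\eps)\sim\eps\log(1/\eps)$ is the binary entropy. Randomized codes reach $1-O(\sqrt{\eps\log\log(1/\eps)})$. We ask whether determinism really costs rate.

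We prove that it does, by carrying the wait-and-push attack on causal channels over to interactive communication. As $\eps\to0$, we show:
\begin{itemize}
\item The capacity of deterministic codes is $1-\Theta(\sqrt{H(\eps)})$. This holds even if the parties decide adaptively when to speak.
\item With a fixed order of speaking, the loss in rate lies between $(1-o(1))\sqrt{H(\eps)}$ and $(1+o(1))\sqrt{2H(\eps)}$. The second expression is exact unless there are binary codes that beat the Gilbert--Varshamov bound.
\item The impossibility result holds for messages of any constant length, however large compared with $1/\eps$.
\end{itemize}
\end{abstract}

\section{Introduction}

Interactive coding, initiated by Schulman \cite{Sch92,Sch96}, protects a conversation against noise. The task is harder than protecting a single message. Each bit depends on the replies that came before it, so an error that goes unnoticed spoils everything said afterwards. One-way codes for an $\eps$ fraction of errors lose only $\Theta(H(\eps))$ in rate, while all known general interactive codes lose at least order $\sqrt\eps$.

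High-rate interactive codes come in two kinds. Randomized codes compare the parties' transcripts by hashing and fail with small probability. Against an adversary who knows the inputs and sees all past communication, they lose $O(\sqrt{\eps\log\log(1/\eps)})$ \cite{Hae14}. Deterministic codes use tree codes and never fail. They lose $O(\sqrt{\eps\log(1/\eps)})$ \cite{CS19}. These works leave open whether deterministic codes can match randomized ones.

In this paper we determine the loss of deterministic codes up to a small constant factor. We consider protocols in which the parties alternate messages of $m$ bits; the basic case is $m=1$. Write $\Cf_m(\eps)$ for the best asymptotic rate of deterministic codes with a fixed order of speaking, and $\Ca_m(\eps)\ge\Cf_m(\eps)$ for the best rate when the order may be adaptive. Section~\ref{sec:model} has the definitions.

One constant from classical coding theory enters the bounds. Let $R(\delta)$ be the best asymptotic rate of binary codes of relative distance $\delta$, and put
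\[
\theta=\liminf_{\delta\to0}\frac{1-R(\delta)}{H(\delta)} .
\]
The Gilbert--Varshamov and Hamming bounds state that $1-H(\delta)\le R(\delta)\le1-H(\delta/2)$ for $\delta\le1/2$ \cite{MS77}. Hence $1/2\le\theta\le1$.

\mypar{Our Results}
We prove two bounds. In both, $o(1)$ refers to $\eps\to0$ and is uniform in $m$.
\begin{enumerate}
\item For every $m$ (Theorem~\ref{thm:upper}),
\[
\Cf_m(\eps)\le1-(1-o(1))\sqrt{2\theta H(\eps)},\qquad
\Ca_m(\eps)\le1-(1-o(1))\sqrt{\theta H(\eps)} .
\]
\item For every $m$, $\Ca_m(\eps)\ge1-(1+o(1))\sqrt{2H(\eps)}$. The same holds for $\Cf_m(\eps)$ when $m\le\eps^{-1/3}$ (Theorem~\ref{thm:lower}). We make no claim about the running time of these codes.
\end{enumerate}

The first bound is the main result. Together the two have the following consequences.
\begin{itemize}
\item Both $\Cf_1(\eps)$ and $\Ca_1(\eps)$ equal $1-\Theta(\sqrt{\eps\log(1/\eps)})$. So for all small $\eps$, private randomness strictly increases interactive capacity against adversarial noise. The code of \cite{Hae14} cannot be derandomized at the same rate, even with unlimited computation.
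\item The loss $1-\Cf_1(\eps)$ is determined to within a factor $\sqrt2+o(1)$. If $\theta=1$, it is asymptotic to $\sqrt{2H(\eps)}$. Any fixed-order code with a smaller leading constant than ours would show that the binary Gilbert--Varshamov bound is not tight.
\item Long messages do not help deterministic codes, since $\Ca_m(\eps)=1-\Theta(\sqrt{H(\eps)})$ for every $m$. By contrast, once $m\ge\poly(1/\eps)$, randomized codes reach the one-way rate $1-\Theta(H(\eps))$ against errors that are fixed in advance \cite{HV17}.
\end{itemize}
We do not determine the leading constant unconditionally, and our upper bound does not apply to randomized codes with bounded error.

\mypar{Previous Work}
Kol and Raz \cite{KR13} began the study of interactive capacity at low noise. Over the binary symmetric channel they achieved rate $1-O(\sqrt{H(\eps)})$ for alternating protocols. Haeupler \cite{Hae14} improved this to $1-O(\sqrt\eps)$ and obtained the adversarial rate quoted above; see \cite{FHRW24} for a recent account. Gelles, Haeupler, Kol, Ron-Zewi and Wigderson \cite{GHKRW16} gave efficient deterministic codes of rate $1-O(\sqrt{H(\eps)})$ for random noise. Cohen and Samocha \cite{CS19} gave deterministic codes of that rate for adversarial noise. What Theorem~\ref{thm:lower} adds for $m=1$ is the leading constant.

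The closest impossibility result is also due to Kol and Raz. They proved an upper bound of $1-\Omega(\sqrt{H(\eps)})$ for random noise, using a protocol with long messages tuned to $\eps$ and assuming a predetermined order of speaking. This bound is cited in \cite{CS19} as matching the deterministic rate. It does not cover bit-by-bit alternating protocols or adaptive codes, however, and in both of those settings random noise permits rate $1-O(\sqrt\eps)$ \cite{Hae14}. It also applies to randomized codes, so it cannot separate them from deterministic ones. Efremenko, Kol, Paramonov and Saxena \cite{EKPS23} showed that protocols with irregular speaking order, over a large alphabet, force the rate away from $1$. For $m=1$, or for adaptive codes, we know of no published upper bound better than the one-way bound $1-\Omega(H(\eps))$.

\mypar{Techniques}
Our starting point is the wait-and-push attack with which Bassily and Smith \cite{BS14} bounded the capacity of causal erasure channels, building on Dey, Jaggi, Langberg and Sarwate \cite{DJLS13}. That attacker first watches without interfering. It then argues that many candidate transmissions remain, uses a bound from coding theory to find two that are close, and spends its budget on confusing them.

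In a conversation the parties can discover the confusion later and recover, so a push does not end the game. We use it to waste time. We look for a stretch in which the code adds little redundancy. In such a stretch there are two executions that begin almost identically, continue identically, and yet concern different branches of the protocol. The adversary gives Alice her half of one execution and Bob his half of the other. Almost the whole stretch is then lost. The attack is repeated, with a threshold that depends on the remaining time and budget.

To measure lost time for an arbitrary code, we show that the parties cannot have said much about a subtree of the protocol unless both can nearly guess where it is. This step is in the tradition of pointer-chasing lower bounds \cite{NW93,KR13}. Rectangle arguments for parties who choose when to speak appear in \cite{HIMS18}. Our code combines rewinding and tree codes \cite{Sch92,Sch96} with sparse linear checks, in the spirit of \cite{GHKRW16,CS19}.

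\section{System Model}\label{sec:model}

A protocol of length $n$ with message length $m$ is a binary tree of depth $n$. A node $v$ at depth $|v|$ belongs to Alice if $\lceil(|v|+1)/m\rceil$ is odd, and to Bob otherwise. Among any $d$ consecutive levels, each party therefore owns at least $d/2-m$. Alice's input $x$ selects a child at each of her nodes, and Bob's input $y$ does so at each of his. The \emph{transcript} $Z=Z(x,y)$ is the resulting path from the root, and $Z_{\le d}$ is its node at depth $d$. An input \emph{agrees with} $v$ if it points towards $v$ at every proper ancestor of $v$ that it labels. Thus $Z$ passes through $v$ exactly when both inputs agree with $v$.

A \emph{code} of length $N$ runs for $N$ rounds. In each round, each party either sends a bit or listens. A party's \emph{view} records, for each round so far, which of the two it did and the bit it sent or heard. Its next action is a deterministic function of its input and view. We use the speak-or-listen channel of \cite{GHS14}:
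\begin{itemize}
\item If exactly one party sends, the other hears that bit, unless the channel pays for a flip.
\item If both send, neither hears anything.
\item If both listen, the channel decides at no cost what each of them hears.
\end{itemize}
Rounds of the last two kinds are \emph{collisions}. The code has \emph{fixed order} if in every round a predetermined party sends and the other listens.

The code tolerates noise $\eps$ if both parties output $Z$ for all inputs and for every channel behavior with at most $\eps N$ flips. Let $N(n)$ be the least length of such a code. The capacity $\Ca_m(\eps)$ is $\limsup_n n/N(n)$. Restricting to fixed-order codes defines $\Cf_m(\eps)$.

Logarithms are binary. The \emph{density} of a set of inputs is its measure under the uniform distribution. We write $M(\ell,d)$ for the largest size of a subset of $\{0,1\}^\ell$ with pairwise Hamming distances at least $d$, so that $R(\delta)=\limsup_\ell\frac1\ell\log M(\ell,\delta\ell)$.

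\section{Upper Bound}\label{sec:upper}

\begin{theorem}\label{thm:upper}
As $\eps\to0$, uniformly in $m$,
\[
\Cf_m(\eps)\le1-(1-o(1))\sqrt{2\theta H(\eps)}
\quad\text{and}\quad
\Ca_m(\eps)\le1-(1-o(1))\sqrt{\theta H(\eps)} .
\]
\end{theorem}

Fix a code that tolerates noise $\eps$. We may assume $N\le2n$. Set $\lambda=1$ if the code has fixed order and $\lambda=2$ otherwise. In this section and in Appendix~\ref{app:upper}, $n$ tends to infinity with all other parameters fixed, and the constants in $O(\cdot)$ and $\poly(n)$ may depend on those parameters. We omit the rounding of lengths and depths, which is absorbed by the $O(\log n)$ terms. To avoid boundary cases we extend the tree to depth $n^2$; the code ignores the added labels and must output $Z_{\le n}$. Put $g=\lceil7\log n\rceil$.

Since the code must be correct on all inputs, the adversary may choose the inputs as it goes. It maintains a set of input pairs, all leading to one node $v$, below which almost nothing has been decided. Its aim is to keep $v$ shallow. The next two definitions make this precise.

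\begin{definition}[Flat and fresh sets]
Let $X$ be a nonempty set of inputs of one party, and let $X^v$ consist of its members that agree with $v$. Write $x|_v$ for the labels of $x$ in the subtree rooted at $v$. The set $X$ is \emph{flat at $v$} if $X=X^v$ and, for uniform $x\in X$, each value of $x|_v$ has at most $4$ times its probability under the uniform distribution. It is \emph{fresh at $v$} if $X^v$ is nonempty and has a subset of at least half its size that is flat at $v$. A node is \emph{fresh for $X\times Y$} if both $X$ and $Y$ are fresh at it.
\end{definition}

\begin{definition}[Scenarios and positions]
A \emph{scenario} at time $t$ with cost $e$ is a product $X\times Y$ of input sets, together with a $t$-round view for each $x\in X$ and for each $y\in Y$. For every pair $(x,y)\in X\times Y$, the channel must be able to produce the two assigned views with at most $e$ flips. A \emph{position} is a scenario in which $X$ and $Y$ have density $2^{-O(n)}$ and are flat at a common node $v$ of depth $O(n)$. Its \emph{lag} is $t-|v|$.
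\end{definition}

We will pass from one position to another only a bounded number of times, so the constants in this definition remain bounded.

The first lemma says that either the transcript soon enters a fresh subtree, or both parties can locate it up to a short list.

\begin{lemma}\label{lem:lists}
Let $d=O(n)$. To every set $X$ of inputs of one party with density at least $2^{-n^2}$, and every $x\in X$, one can assign a list $\Lambda(X,x)$ of at most $n^6$ nodes of depth $d$ so that the following holds. If $(x,y)$ is uniform on a product $X\times Y$ of two such sets, then with probability $1-O(1/n)$, either $Z_{\le d+g}$ is fresh for $X\times Y$, or $Z_{\le d}\in\Lambda(X,x)\cap\Lambda(Y,y)$.
\end{lemma}

Consider a position with sets $X,Y$ and node $v$, and write $Z[d]=Z_{\le|v|+d}$. A \emph{wait} of $s$ rounds is the following experiment. Draw $(x,y)$ uniformly from $X\times Y$ and run the next $s$ rounds without flips. Whenever both parties listen, give them independent uniform bits.

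Let $V_A,V_B$ be the new parts of the two views. Let $X[V_A]$ be the set of inputs in $X$ that act as in $V_A$ when they hear the bits prescribed by $V_A$, and define $Y[V_B]$ likewise. Given $(V_A,V_B)$, the pair $(x,y)$ is uniform on $X[V_A]\times Y[V_B]$, which is a scenario of unchanged cost. Let $r_A$ count the rounds in which Alice listens and Bob sends, and let $r_B$ count those in which Bob listens and Alice sends.

We say that the wait \emph{stalls at $d$} if the node $\zeta=Z[d+g]$ is fresh for $X[V_A]\times Y[V_B]$, and the sets $X[V_A]^\zeta$ and $Y[V_B]^\zeta$ contain at least a $2^{-2s-d-g}/n$ fraction of $X$ and $Y$ respectively. Passing to the flat subsets then gives a position at $\zeta$ whose lag has increased by $s-d-g$.

\begin{lemma}\label{lem:wait}
For every position, every wait and every $d=O(n)$, there are two lists of at most $n^6$ nodes, one determined by $(x,V_A)$ and the other by $(y,V_B)$, such that with probability $1-O(1/n)$ at least one of the following holds:
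\begin{enumerate}
\item[(i)] the wait stalls at $d$;
\item[(ii)] both lists contain $Z[d]$, and $r_A,r_B\ge d/2-10\log n$.
\end{enumerate}
\end{lemma}

Since $r_A+r_B\le s$, case (ii) is impossible when $d=s+21\log n$. So the adversary can always wait any number of rounds while losing only $O(\log n)$ in lag.

To compare executions with different orders of speaking, picture one wire leaving each party. A \emph{wire history} for $L$ rounds is a string $w=((\alpha_t,\beta_t))_{t\le L}\in(\{0,1\}^2)^L$. Alice's input \emph{follows} $w$ if, when she is given $\beta_t$ in every round $t$ in which she listens, she sends $\alpha_t$ in every round $t$ in which she sends. For Bob the roles of $\alpha$ and $\beta$ are exchanged. If both inputs follow $w$, the channel can produce the corresponding views with no flips. This is true regardless of how the earlier views were produced.

The next lemma shows that if waiting gains little, then many wire histories are consistent with rapid progress down the tree.

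\begin{lemma}\label{lem:dense}
Consider a position with sets $X,Y$ and node $v$, a wait of $L$ rounds, and $0\le k\le L$. Suppose the wait never stalls at $L-k$. Then there is a set $W$ of at least $4^L2^{-\lambda k}/\poly(n)$ wire histories with the following property. For each $w\in W$ there are a node $z$, lying $L-k$ levels below $v$, and sets $X_w\subseteq X$ and $Y_w\subseteq Y$, whose members follow $w$ and agree with $z$, such that
\[
\frac{|X_w|}{|X|},\ \frac{|Y_w|}{|Y|}\ \ge\ \frac{2^{-(L-k)/2-2k}}{\poly(n)} .
\]
\end{lemma}

The last lemma is the attack itself.

\begin{lemma}[Wait or push]\label{lem:push}
Let $\rho,\gamma,\delta\in(0,1/10)$ be constants with $1-R(\delta)>\lambda\rho/\gamma$. Let $L=\Theta(n)$ and $\ell=\gamma L$. From any position with at least $\ell+L$ rounds remaining, the adversary can reach a position of one of three kinds:
\begin{enumerate}
\item[(a)] $\ell$ rounds later, with the same cost, and with lag larger by at least $\rho\ell-O(\log n)$;
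\item[(b)] $\ell+L$ rounds later, with the same cost, and with lag larger by at least $\rho L-O(\log n)$;
\item[(c)] $\ell+L$ rounds later, with cost larger by at most $(\delta+\rho)\ell$, and with lag larger by at least $(1-6\gamma-4\rho)L-O(\log n)$.
\end{enumerate}
\end{lemma}

The four lemmas are proved in Appendix~\ref{app:upper}.

\paragraph{Proof of Theorem~\ref{thm:upper}:}
Consider any position at time $N$ with cost at most $\eps N$. Alice's output depends only on $x$, Bob's depends only on $y$, and both equal $Z_{\le n}$. So $Z_{\le n}$ is constant on $X\times Y$. If $|v|<n$, flatness gives each node of depth $n$ probability at most $16\cdot2^{-(n-|v|)}$. Hence $|v|\ge n-4$, that is,
\begin{equation}\label{eq:end}
N-n\ \ge\ \text{lag}-4 .
\end{equation}
The set of all inputs at time $0$ is a position of lag $0$. A single wait of $N$ rounds now shows that $N\ge n-O(\log n)$, so $N=\Theta(n)$.

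It remains to build up a large lag. Fix $\eta\in(0,1/10)$ and let $\eps$ be small in terms of $\eta$. Below, $o(1)$ refers to $\eps\to0$ with $\eta$ fixed. Put
\[
\kappa=\frac{\theta H(\eps)}{2\lambda},\qquad \xi=\eta^3\sqrt\kappa,\qquad \gamma=\frac1{\log^2(1/\eps)},\qquad L=\xi N,\qquad \ell=\gamma L .
\]
The adversary keeps two numbers, both initially $1$. The number $\tau$ is the fraction of rounds remaining, and $\sigma$ is a lower bound on the fraction of the budget $\eps N$ remaining. While $\sigma,\tau\ge\eta$, it applies Lemma~\ref{lem:push} with $\rho$ and $\delta<1/2$ given by
\[
q=\sqrt{\sigma/\tau}\in[\eta^{1/2},\eta^{-1/2}],\qquad \rho=q\sqrt\kappa,\qquad H(\delta)=(1+\eta)\frac{\lambda\rho}{\theta\gamma}.
\]
Here $\delta\to0$ as $\eps\to0$. The definition of $\theta$ therefore gives $1-R(\delta)>\lambda\rho/\gamma$, as the lemma requires.

We have $\log(1/\delta)=(\frac12+o(1))\log(1/\eps)$. It follows that
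\[
\delta=(1+\eta+o(1))\frac{\rho\eps}{\gamma\kappa},
\]
and in particular $\rho=o(\delta)$. So outcome (c) uses at most $(1+2\eta)q\eta^3\cdot\eps N$ flips. After that outcome we lower $\sigma$ by $\Delta\sigma=(1+2\eta)q\eta^3$; after the others, $\Delta\sigma=0$. We lower $\tau$ by $\Delta\tau=\gamma\xi$ after (a), and by $\Delta\tau=(1+\gamma)\xi$ after (b) or (c).

Both decrements are at most $\eta^2$, so neither time nor budget runs out. There are at most $1/(\gamma\xi)$ steps. The parameters of each step depend only on the sequence of earlier outcomes, so they come from a finite set that does not depend on $n$.

Now track $\Phi=2\sqrt{\kappa\sigma\tau}$. In one step, $\sigma$ and $\tau$ each keep at least a $1-\eta$ fraction of their values. By the mean value theorem, $\Phi$ drops by
\[
\Delta\Phi\le(1+\eta)\Big(\rho\,\Delta\tau+\frac{\sqrt\kappa}{q}\,\Delta\sigma\Big).
\]
Up to $O(\log n)$, the lag grows by $\rho\,\Delta\tau\,N$ in case (a) and by $\rho\,\Delta\tau\,N/(1+\gamma)$ in case (b). In case (c) it grows by $(1-o(1))\xi N$, while $\Delta\Phi\le(1+\eta)(1+2\eta+o(1))\xi$. In every case, then, the lag grows by at least $(1-4\eta)N\Delta\Phi-O(\log n)$.

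Initially $\Phi=2\sqrt\kappa$, and when the process stops, $\Phi\le2\sqrt{\kappa\eta}$. The adversary waits out the remaining rounds. By \eqref{eq:end},
\[
N-n\ \ge\ (1-4\eta)(1-\sqrt\eta)\,2\sqrt\kappa\,N-O(\log n).
\]
Since $2\sqrt\kappa=\sqrt{2\theta H(\eps)/\lambda}$ and $\eta$ is arbitrary, both bounds follow. How small $\eps$ had to be did not depend on $m$. \hfill$\Box$

\section{Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
As $\eps\to0$, uniformly in $m$, we have $\Ca_m(\eps)\ge1-(1+o(1))\sqrt{2H(\eps)}$. If $m\le\eps^{-1/3}$, the same bound holds for $\Cf_m(\eps)$.
\end{theorem}

The code simulates the protocol in blocks of $B$ bits and checks each block with $h$ parity bits. A failed check discards $h$ blocks at once. We let $h$ grow slowly, so that rewinding takes negligible time and the damage from a mistaken rewind is also negligible. The only significant costs are then the parity bits and the time during which errors stay hidden.

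Let $h=\lceil(\log(1/\eps))^{1/3}\rceil$, and choose an integer
\[
B=(1+o(1))\,\frac{h}{\sqrt{H(\eps)/2}} .
\]
If $m\le\eps^{-1/3}$, we can and do take $B$ to be a multiple of $2m$. The code will withstand $K=\lceil(1+1/h)\eps n\rceil$ flips. We extend the protocol beyond depth $n$ with all labels equal to $0$.

We use matrices $G_0,G_1,\ldots\in\mathbb F_2^{h\times B}$, to be chosen in Lemma~\ref{lem:episode}, and Schulman's tree codes \cite{Sch96}. The fact we need about the latter is this. There is an alphabet $\Sigma$ of absolute constant size such that, for every depth, one can assign a symbol of $\Sigma$ to each nonempty binary string up to that depth with the following property. If two strings of length $t$ first differ in position $j$, then the symbols of their prefixes of lengths $j,\dots,t$ differ in at least $(t-j+1)/2$ places.

The code runs for $J$ iterations, in each of which Bob accepts or rejects. His verdicts define a \emph{stack} of iteration numbers, called \emph{slots}. Iteration $t$ first pushes slot $t$. A rejection then pops the top $h$ slots, or all slots if there are fewer. Alice keeps an estimate of the verdicts so far and uses the stack defined by that estimate. Each party stores a $B$-bit \emph{record} for every iteration. Iteration $t$ has three steps.
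\begin{enumerate}
\item Each party concatenates its records of the slots on its stack, obtaining a node of the protocol. It runs the protocol for $B$ rounds from that node, stores the bits sent and heard as its record $T^A_t$ or $T^B_t$, and pushes $t$.
\item Alice sends $\sum_iG_{t-i}T^A_i$, where $i$ ranges over her stack. She also sends an alarm bit. The alarm is set if, for some slot $i$ on her stack, the estimate she used in iteration $i$ is not a prefix of her current estimate.
\item Bob accepts if he hears no alarm and the sum he hears equals $\sum_iG_{t-i}T^B_i$, taken over his stack. He sends the tree code symbol of his verdicts so far. Alice's new estimate is a verdict sequence whose encoding is nearest to the symbols she has received.
\end{enumerate}
At the end, each party outputs the first $n$ bits of the concatenated records on its stack. If $2m$ divides $B$, all blocks have the same order of speaking, so the code has fixed order.

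We treat errors in the control information and errors in the data separately. The proofs of the two lemmas are in Appendix~\ref{app:lower}.

\subsection{Control Errors}

Iteration $t$, and also slot $t$, is \emph{misaligned} if Alice begins it with a wrong estimate. An iteration is \emph{faulty} if it is misaligned or if the channel flips a bit in its second step.

\begin{lemma}\label{lem:control}
If there are at most $K$ flips, then at most $4K$ iterations are misaligned and at most $5K$ are faulty. Moreover, Alice's final estimate is correct in its first $J-4K$ positions.
\end{lemma}

\subsection{Data Errors}

Put $E_t=0$ if slot $t$ is misaligned, and $E_t=T^A_t+T^B_t$ otherwise. In the latter case the parties use the same order of speaking, so $E_t$ is exactly the pattern of flips in the first step. Hence the Hamming weights $|E_t|$ sum to at most $K$.

A slot is \emph{bad} if it is misaligned or $E_t\ne0$. An \emph{episode} begins when a bad slot is pushed onto Bob's stack while that stack holds no other bad slot. It ends with the iteration that pops this slot, or with iteration $J$.

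\begin{lemma}\label{lem:episode}
The matrices $G_i$ can be chosen so that the following holds in every execution. If an episode has $D$ iterations, of which $f$ are faulty, and its vectors $E_t$ have total weight $e$, then
\[
\Big(1-\frac6h\Big)D\ \le\ \frac{e\log B}{h}+f+1 .
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:lower}}

There are at most $5K$ bad slots, and hence at most $5K$ episodes. By Lemmas~\ref{lem:control} and~\ref{lem:episode}, their total length is at most
\[
Q=\Big\lceil\frac{K(\log B)/h+10K}{1-6/h}\Big\rceil .
\]

Let $\Gamma_t$ be the number of slots below the lowest bad slot on Bob's stack after iteration $t$, or the height of the stack if it has no bad slot. Each of these slots was simulated without flips, at a time when both parties' stacks consisted of exactly the slots below it. By induction, both parties' records of these slots spell the first $B\Gamma_t$ bits of $Z$.

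An iteration that is neither faulty nor part of an episode raises $\Gamma$ by one. The value of $\Gamma$ can fall only in a faulty iteration or in the last iteration of an episode, and then by at most $h$. Therefore
\[
\Gamma_t\ge t-Q-5K-10Kh .
\]
Take $J=\lceil n/B\rceil+Q+9K+14Kh$. Then $\Gamma_{J-4K}\ge\lceil n/B\rceil+4Kh$. Whatever the last $4K$ verdicts are, they cannot remove the bottom $\lceil n/B\rceil$ slots. By Lemma~\ref{lem:control}, this applies to Alice's final stack as well as Bob's. Both outputs are thus correct.

Since $h^2=o(\log B)$, we have $J=\lceil n/B\rceil+(1+o(1))K(\log B)/h$. Each iteration takes $B+h+O(1)$ rounds, and $\eps\log B=(1+o(1))H(\eps)/2$. As $n\to\infty$, the ratio $N/n$ therefore tends to
\[
1+(1+o(1))\Big(\frac hB+\frac{\eps B\log B}{h}\Big)=1+(1+o(1))\sqrt{2H(\eps)} .
\]
For small $\eps$ this is less than $1+1/h$. So $\eps N\le K$ for large $n$, and the code tolerates noise $\eps$. \hfill$\Box$

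\appendix

\section{Proofs of Section~\ref{sec:upper}}\label{app:upper}

\subsection{Proof of Lemma~\ref{lem:lists}}

The \emph{deficiency} of a random bit string is its length minus its entropy. Equivalently, it is the Kullback--Leibler divergence of its law from the uniform law. A uniform $x\in X$ has deficiency at most $n^2$. Put $a(v)=|X^v|/|X|$ and $b(v)=|Y^v|/|Y|$, so that $Z$ passes through $v$ with probability $a(v)b(v)$.

Call a node $v$ of depth $d+g$ \emph{stale for $X$} if $a(v)>0$ and $X$ is not fresh at $v$. Call it \emph{heavy for $X$} if $a(v)\ge n^{-3}$. We bound both kinds of node.

\emph{Stale nodes.} Let $\Delta_v$ be the deficiency of $x|_v$ for uniform $x\in X^v$. Suppose $\Delta_v\le1/8$. By Pinsker's inequality, $x|_v$ is within total variation distance $1/4$ of uniform. The values that have more than twice their uniform probability then carry mass at most $1/2$. Deleting the inputs with those values leaves a set that is flat at $v$. So every stale node has $\Delta_v>1/8$.

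The labels at depths less than $d+g$ determine which nodes of depth $d+g$ the input agrees with. Given those labels, the conditional entropy of $x|_v$ is therefore at most its length minus $a(v)\Delta_v$. The subtrees are disjoint, so subadditivity of entropy gives $\sum_va(v)\Delta_v\le n^2$. Hence
\begin{equation}\label{eq:stale}
\sum_{v\text{ stale for }X}a(v)\le8n^2 .
\end{equation}
By Markov's inequality, with probability at least $1-8/n$ the input $x$ agrees with at most $n^3$ stale nodes.

\emph{Heavy nodes.} Let $\omega$ be a node of depth $d$ with a heavy descendant $v$. Consider the event that $x$ points towards $v$ at all of its nodes on the path from $\omega$ to $v$. This event depends only on $x|_\omega$. Its probability is some $p\ge n^{-3}$ for uniform $x\in X$, and is at most $2^{m-g/2}\le p/8$ for a completely uniform input. By data processing, for uniform $x\in X$ the deficiency of $x|_\omega$ is at least
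\[
p\log8+(1-p)\log(1-p)\ \ge\ p(3-\log \mathrm e)\ \ge\ n^{-3}.
\]
These deficiencies sum to at most $n^2$ over all $\omega$. So at most $n^5$ nodes of depth $d$ have a heavy descendant.

\emph{The lists.} Let $\Lambda(X,x)$ contain the depth-$d$ ancestors of all nodes that are heavy for $X$. If $x$ agrees with at most $n^3$ stale nodes, include their depth-$d$ ancestors too. The list has at most $n^6$ entries. Define $\Lambda(Y,y)$ in the same way.

If $Z_{\le d+g}$ is not fresh for $X\times Y$, it is stale for $X$ or for $Y$. By \eqref{eq:stale}, the probability that it is stale for $X$ but not heavy for $Y$ is at most $8n^2\cdot n^{-3}$. If it is stale for $X$ and heavy for $Y$, then $Z_{\le d}$ is on both lists, unless $x$ agrees with more than $n^3$ stale nodes. The case of a node that is stale for $Y$ is symmetric. The total exceptional probability is at most $32/n$. \hfill$\Box$

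\subsection{Proof of Lemma~\ref{lem:wait}}

There are at most $4^s2^{d+g}$ possible pairs $(V_A,\zeta)$, where $\zeta=Z[d+g]$. Each occurs with probability at most $|X[V_A]^\zeta|/|X|$. The same is true for Bob. So the size conditions in the definition of stalling hold with probability at least $1-2/n$. When they hold, $X[V_A]$ and $Y[V_B]$ have density $2^{-O(n)}\ge2^{-n^2}$.

Take the lists $\Lambda(X[V_A],x)$ and $\Lambda(Y[V_B],y)$ of Lemma~\ref{lem:lists} for depth $|v|+d$. Use the empty list for a set of density below $2^{-n^2}$. Applying that lemma conditionally on $(V_A,V_B)$, we find that with probability $1-O(1/n)$ the wait stalls or both lists contain $Z[d]$.

It remains to bound the probability that Alice's list contains $Z[d]$ although $r_A$ is small. Fix $x$ and integers $i,c$. Consider runs in which Alice listens exactly $i$ times, and Bob also listens in exactly $c$ of those rounds. In such runs $r_A=i-c$. We use three facts.
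\begin{itemize}
\item Alice's view is determined by the bits she hears, so at most $2^i$ views are possible.
\item By flatness, $y$ agrees with any given node $d$ levels below $v$ with probability at most $4\cdot2^{m-d/2}$.
\item For fixed $y$, a given view of Alice arises in such a run with probability at most $2^{-c}$. This is because $c$ successive uniform bits must match that view.
\end{itemize}
So the probability of such a run with $Z[d]$ on Alice's list is $O(n^62^{i-c-d/2})$. Summing over the $O(n^2)$ pairs $(i,c)$ with $i-c<d/2-10\log n$ gives $O(n^{-2})$. The argument for Bob is the same. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:dense}}

Put $d=L-k$. We realize the wait on two wires. A party that sends puts its bit on its own wire. A party that listens puts a new uniform bit on its own wire and hears the other wire. The views then have the required distribution. Alice's view is determined by $x$ and the wire history $w$, and Bob's by $y$ and $w$.

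Since the wait never stalls, case (ii) of Lemma~\ref{lem:wait} has probability at least $1/2$. Let $i$ and $j$ be the numbers of rounds in which Alice and Bob listen. In case (ii) we have $i+j\ge r_A+r_B\ge d-20\log n$. For a fixed-order code, $i+j=L$ always. Thus for either value of $\lambda$,
\begin{equation}\label{eq:listen}
i+j\ \ge\ L-(\lambda-1)k-20\log n .
\end{equation}

Fix values $i,j$ satisfying \eqref{eq:listen} and one index into each list. Call the selected entries the parties' \emph{guesses}. Let $\mathcal G$ be the event that the listening counts are $i$ and $j$ and both guesses equal $Z[d]$. There are $O(n^{14})$ choices, so one of them has $\pr(\mathcal G)\ge3p$, where $p=n^{-15}$.

Let $\bar a(w)$ be the fraction of $X$ that follows $w$ and listens $i$ times. Let $a(w,z)$ be the fraction of $X$ that, in addition, guesses $z$ and agrees with $z$. Define $\bar b(w)$ and $b(w,z)$ for Bob. Here $z$ ranges over the nodes $d$ levels below $v$. By flatness,
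\begin{equation}\label{eq:ab}
a(w,z),\ b(w,z)=O(2^{-d/2}).
\end{equation}
The probability of obtaining history $w$ with counts $i,j$, and the probability of obtaining $w$ together with $\mathcal G$, are respectively
\[
P(w)=2^{-i-j}\,\bar a(w)\bar b(w),\qquad P_{\mathcal G}(w)=2^{-i-j}\sum_za(w,z)b(w,z).
\]
Define
\[
W=\{w:\ P(w)\ge p\,4^{-L}\ \text{ and }\ P_{\mathcal G}(w)\ge p\,P(w)\}.
\]
The histories that violate the first condition contribute at most $p$ to $\pr(\mathcal G)$, and so do those that violate the second. Hence $\sum_{w\in W}P(w)\ge p$.

Fix $w\in W$ and let $z$ maximize $a(w,z)b(w,z)$. Each input makes one guess, so $\sum_{z'}a(w,z')\le\bar a(w)$, and likewise for Bob. By the Cauchy--Schwarz inequality,
\[
p\,\bar a(w)\bar b(w)\le\sum_{z'}a(w,z')b(w,z')\le\sqrt{a(w,z)b(w,z)}\,\sqrt{\bar a(w)\bar b(w)} .
\]
Consequently
\begin{equation}\label{eq:popular}
a(w,z)b(w,z)\ \ge\ p^2\,2^{i+j}P(w).
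\end{equation}

By \eqref{eq:ab} and \eqref{eq:popular}, $P(w)\le\poly(n)\,2^{-i-j-d}$. Using \eqref{eq:listen}, we get
\[
|W|\ge2^{i+j+d}/\poly(n)\ge4^L2^{-\lambda k}/\poly(n).
\]
In the other direction, \eqref{eq:listen}, \eqref{eq:popular} and $P(w)\ge p4^{-L}$ give $a(w,z)b(w,z)\ge2^{-d-2k}/\poly(n)$. By \eqref{eq:ab}, each factor is at least $2^{-d/2-2k}/\poly(n)$. Let $X_w$ and $Y_w$ be the sets that these two factors count. \hfill$\Box$

\subsection{Proof of Lemma~\ref{lem:push}}

Let the position have sets $X,Y$ and node $v$, and put $k=\rho L$.

\emph{Waiting.} Perform a wait of $\ell$ rounds. The number of collisions is $\ell-r_A-r_B$. Suppose it exceeds $\rho\ell$ with probability at least $1/2$. Then Lemma~\ref{lem:wait} shows that the wait stalls at $(1-\rho)\ell+21\log n$ with positive probability, which gives (a).

Otherwise, apply Lemma~\ref{lem:wait} with $d=\ell+21\log n$, and put $D=d+g$. With probability at least $1/3$, the wait stalls at $d$ and has at most $\rho\ell$ collisions. By flatness, each value of $Z[D]$ has probability at most $16\cdot2^{-D}$. So at least $2^D/48\ge2^\ell$ distinct nodes $\zeta=Z[D]$ occur in such runs.

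Choose one such run for each of these nodes $\zeta$. It yields a position at $\zeta$, whose sets $X_\zeta$ and $Y_\zeta$ contain at least a $2^{-3\ell}/\poly(n)$ fraction of $X$ and $Y$. All members of $X_\zeta$ have the same view of these $\ell$ rounds. Let $u(\zeta)\in\{0,1\}^\ell$ be the string of bits sent or heard in that view. The corresponding string for $Y_\zeta$ differs from $u(\zeta)$ only at collisions, and hence in at most $\rho\ell$ places.

\emph{Finding two close executions.} Suppose that from one of these positions a further wait of $L$ rounds can stall at $L-k$. Then (b) holds. If not, Lemma~\ref{lem:dense} gives a set $W_\zeta$ for every $\zeta$. By averaging, some wire history $w$ lies in $W_\zeta$ for at least $2^{\ell-\lambda k}/\poly(n)$ of the nodes.

Since $1-R(\delta)>\lambda\rho/\gamma=\lambda k/\ell$, this number exceeds $M(\ell,\delta\ell)$ for large $n$. So two of these nodes, $\zeta\ne\zeta'$, have strings $u(\zeta)$ and $u(\zeta')$ at Hamming distance less than $\delta\ell$. The two strings may be equal.

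\emph{Pushing.} Let $X'\subseteq X_\zeta$ be Alice's set from Lemma~\ref{lem:dense} for $(\zeta,w)$. Let $Y'\subseteq Y_{\zeta'}$ be Bob's set for $(\zeta',w)$. Each input keeps the view it has in its own execution. We claim that $X'\times Y'$ is a scenario with additional cost at most $(\delta+\rho)\ell$.

The earlier rounds are covered by the original position, because $X'\times Y'\subseteq X\times Y$. In the next $\ell$ rounds, a flip is needed only when one party sends a bit and the other must hear the opposite bit. The two parties' strings differ in at most $(\delta+\rho)\ell$ places, so that many flips suffice. In the last $L$ rounds both inputs follow $w$, and no flips are needed. This proves the claim.

\emph{The time lost.} Suppose the paths to $\zeta$ and $\zeta'$ separate at a node of Alice. In the other case, exchange the roles of the parties below. For every pair in $X'\times Y'$, the transcript reaches the separating node and then turns towards $\zeta$.

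On the other hand, all members of $Y'$ agree with a node $z'$ lying $L-k$ levels below $\zeta'$, and
\begin{equation}\label{eq:size}
|Y'|/|Y|\ \ge\ 2^{-3\ell-(L-k)/2-2k}/\poly(n).
\end{equation}
Put $d'=7\ell+4k$, and let $\omega$ be any possible value of $Z[d']$, with depth still measured from $v$. Agreeing with $z'$ fixes at least $(D+L-k)/2-m$ of Bob's labels in the subtree of $v$. Agreeing with $\omega$ fixes at least $(d'-D)/2-m$ others, since the two paths separate within $D$ levels of $v$. Because $Y$ is flat at $v$, the fraction of $Y$ that agrees with both nodes is $O(2^{-(L-k+d')/2})$. By \eqref{eq:size}, the fraction of $Y'$ that agrees with $\omega$ is at most
\[
\poly(n)\,2^{3\ell+2k-d'/2}=\poly(n)\,2^{-\ell/2}.
\]

Apply Lemma~\ref{lem:lists} to $X'\times Y'$ at depth $|v|+d'$. Alice's list does not depend on $y$, so by the last bound it contains $Z[d']$ with exponentially small probability. Hence $Z[d'+g]$ is fresh for $X'\times Y'$ with probability $1-O(1/n)$. Some fresh node at that depth therefore has probability at least $2^{-d'-g-1}$. The flat subsets at this node have density $2^{-O(n)}$ and form a position. The lag has grown by
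\[
\ell+L-d'-g=(1-6\gamma-4\rho)L-g,
\]
which is (c). \hfill$\Box$

\section{Proofs of Section~\ref{sec:lower}}\label{app:lower}

\subsection{Proof of Lemma~\ref{lem:control}}

Suppose Alice's estimate after $t$ symbols is wrong, and first errs in position $j$. Its encoding agrees with the true encoding before position $j$ and differs from it in at least half of the positions $j,\dots,t$. It is also at least as close to the received word as the true encoding is. So at least a quarter of the symbols $j,\dots,t$ were corrupted. For $t=J$ this gives $j>J-4K$, which is the last claim.

Now take the largest $t$ with a wrong estimate, together with its interval $[j,t]$. Repeat among the times before $j$, and continue. The resulting intervals are disjoint and cover every time at which the estimate is wrong. Their total length is at most $4K$, which bounds the number of misaligned iterations. At most $K$ further iterations have a flip in their second step. \hfill$\Box$

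\subsection{Proof of Lemma~\ref{lem:episode}}

Renumber the iterations of the episode as $0,\dots,D-1$. Each iteration pushes one slot. Each rejection that does not end the episode pops $h$ slots lying above slot $0$. So there are at most $D/h+1$ rejections. Let $C$ be the set of iterations of the episode that are not faulty and in which Bob accepts. Then
\[
D\le|C|+f+D/h+1 ,
\]
and it suffices to ensure that
\begin{equation}\label{eq:hash}
h|C|\le e\log B+5D .
\end{equation}

In an iteration $t\in C$ the two stacks are equal and there is no alarm, so no slot on the stack is misaligned. If slot $0$ is misaligned, then $C$ is empty and \eqref{eq:hash} holds. Otherwise $E_0\ne0$. The slots below slot $0$ are not bad, so
\begin{equation}\label{eq:collision}
\sum_{i\in S_t}G_{t-i}E_i=0\qquad\text{for all }t\in C .
\end{equation}
Here $S_t\subseteq\{0,\dots,t\}$ is the set of slots of the episode that are on the stack during the second step of iteration $t$. It contains $0$ and is determined by the verdicts within the episode.

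Choose the matrices independently and uniformly at random. Fix $D$, a verdict sequence, a set $C$, and vectors $E_0\ne0,E_1,\dots,E_{D-1}$. The sum in \eqref{eq:collision} involves only $G_0,\dots,G_t$, and $G_t$ occurs only in the term $G_tE_0$. The sum is therefore uniform given the earlier matrices, and \eqref{eq:collision} has probability $2^{-h|C|}$. If \eqref{eq:hash} fails, this is less than $B^{-e}2^{-5D}$.

There are at most $4^D$ choices of the verdicts and of $C$. The sum of $B^{-e}$ over all choices of the vectors is at most $(1+1/B)^{BD}\le3^D$. So the probability that some choice satisfies \eqref{eq:collision} and violates \eqref{eq:hash} is at most
\[
\sum_{D\ge1}\Big(\frac{12}{32}\Big)^D=\frac35<1 .
\]
Suitable matrices therefore exist. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BS14} R.~Bassily and A.~Smith. Causal erasure channels. In \emph{SODA}, 2014. arXiv:1409.3893.

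\bibitem{CS19} G.~Cohen and S.~Samocha. Capacity-approaching deterministic interactive coding schemes against adversarial errors. ECCC Report TR19-147, 2019.

\bibitem{DJLS13} B.~K. Dey, S.~Jaggi, M.~Langberg, and A.~D. Sarwate. Upper bounds on the capacity of binary channels with causal adversaries. \emph{IEEE Trans. Inf. Theory}, 59(6), 2013.

\bibitem{EKPS23} K.~Efremenko, G.~Kol, D.~Paramonov, and R.~R. Saxena. The rate of interactive codes is bounded away from 1. In \emph{STOC}, 2023.

\bibitem{FHRW24} D.~Fathollahi, B.~Haeupler, N.~Resch, and M.~Wootters. Interactive coding with small memory and improved rate. arXiv:2408.06541, 2024.

\bibitem{GHKRW16} R.~Gelles, B.~Haeupler, G.~Kol, N.~Ron-Zewi, and A.~Wigderson. Towards optimal deterministic coding for interactive communication. In \emph{SODA}, 2016.

\bibitem{GHS14} M.~Ghaffari, B.~Haeupler, and M.~Sudan. Optimal error rates for interactive coding I: Adaptivity and other settings. In \emph{STOC}, 2014.

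\bibitem{Hae14} B.~Haeupler. Interactive channel capacity revisited. In \emph{FOCS}, 2014. arXiv:1408.1467.

\bibitem{HV17} B.~Haeupler and A.~Velingker. Bridging the capacity gap between interactive and one-way communication. In \emph{SODA}, 2017. arXiv:1605.08792.

\bibitem{HIMS18} K.~Hoover, R.~Impagliazzo, I.~Mihajlin, and A.~Smal. Half-duplex communication complexity. In \emph{ISAAC}, 2018.

\bibitem{KR13} G.~Kol and R.~Raz. Interactive channel capacity. In \emph{STOC}, 2013.

\bibitem{MS77} F.~J. MacWilliams and N.~J.~A. Sloane. \emph{The Theory of Error-Correcting Codes}. North-Holland, 1977.

\bibitem{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 22(1), 1993.

\bibitem{Sch92} L.~J. Schulman. Communication on noisy channels: A coding theorem for computation. In \emph{FOCS}, 1992.

\bibitem{Sch96} L.~J. Schulman. Coding for interactive communication. \emph{IEEE Trans. Inf. Theory}, 42(6), 1996.

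\end{thebibliography}

\end{document}
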